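\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{observation}[theorem]{Observation}
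\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Which graphs have a subcritical contact process?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35 (Primary) 82C22, 60K37, 60J80 (Secondary)}
\keywords{contact process, unbounded degrees, random environment, renormalization}

\begin{abstract}
We determine when the contact process on an infinite, connected, locally finite graph has an extinction phase. The infection crosses each edge at rate $\la$, and a vertex $v$ of degree $d_v$ recovers at rate $\delta_v\in(0,1]$; the classical process has $\delta\equiv1$. We prove that the process dies out for some $\la>0$ if and only if
\[
\liminf_{n\to\infty}\frac1n\max_S\Big(|\partial S|+\sum_{v\in S}\log\frac{d_v}{\delta_v}\Big)<\infty,
\]
where $S$ ranges over the connected sets of $n$ vertices containing a fixed root, and $\partial S$ is the outer vertex boundary. When the condition fails, the process survives locally for every $\la>0$. This has the following consequences.
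\begin{itemize}
\item On every graph, the thresholds for global and local survival satisfy $\la_1\le\la_2\le C\la_1^{c}$ with absolute constants. In particular they vanish together.
\item On $\Z$ with iid recovery rates, the process survives for all $\la>0$ if and only if $\E[\log(1/\delta_0)]=\infty$.
\item On a critical Galton-Watson tree conditioned to be infinite, the classical process has an extinction phase if and only if the offspring variance is finite.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In the contact process of Harris \cite{Har74}, an infected vertex of a graph transmits the infection along each incident edge at rate $\la$ and recovers at rate $1$. An infinite graph has two critical values $\la_1\le\la_2$. Above $\la_1$ the infection can last forever, and above $\la_2$ it can return to a fixed vertex at arbitrarily late times. If the degrees are bounded, then $\la_1>0$ by comparison with a branching process. If they are not, the infection lingers near vertices of high degree, and the extinction phase may disappear.

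On which graphs does this happen? Pemantle \cite{Pem92} found Galton-Watson trees with $\la_1=0$. M\'enard and Singh \cite{MS16} took up the question for general graphs and proved a sufficient condition for $\la_1>0$, which covers random geometric graphs and Delaunay triangulations. For supercritical Galton-Watson trees, $\la_1>0$ exactly when the offspring distribution has an exponential moment \cite{BNNS21,HD20}. There are also recent criteria for one-dimensional networks \cite{JLM25} and for random trees of cliques \cite{KSV26}. On general graphs, Jahnel, L\"uchtrath and M\"onch \cite{JLM26} showed that a positive bond percolation threshold is necessary for $\la_1>0$, and noted that it is not sufficient. To our knowledge, no necessary and sufficient condition was known, even within the class of trees.

We give such a condition for all graphs. A related dichotomy appears in the work of Bartha, Komj\'athy and Valesin \cite{BKV} on degree-penalized contact processes. They prove extinction by erasing loops from infection paths, and they prove survival by finding one of two structures: a row of stars, or a subgraph in which all degrees are large. We show that for the unpenalized process, our conditions for extinction and survival leave no gap between them. A reversible chain of trees gives extinction unless, at every large scale, some connected set has a large boundary or a large product of degrees. In that case the infection survives, however unevenly the stars and the high degrees are placed in the set. This last statement is the main part of the work.

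The proof allows the recovery rates to vary, so it also applies in random environments. On $\Z$ it closes the gap between the extinction condition of Liggett \cite{Lig91} and the survival condition of Newman and Volchan \cite{NV96}. Table \ref{table} collects the results, and Section \ref{sec:discussion} discusses further literature.

\begin{table}[t]
\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l||l|l}
\textbf{Setting}&\textbf{Extinction for small $\la$}&\textbf{Local survival for all $\la>0$}\\\hline\hline
Any graph, any $\delta\le1$&$\kappa<\infty$&$\kappa=\infty$\\\hline
Trees and planar graphs, $\delta\equiv1$&$\liminf_n a_n<\infty$&$a_n\to\infty$\\\hline
$\Z$, iid rates&$\E[W]<\infty$&$\E[W]=\infty$\\\hline
$\Z^d$, iid rates&$\int_0^\infty\P(W>u)^{1/d}\,\mathrm du<\infty$&$\E[W^d]=\infty$\\\hline
Kesten's tree, $\delta\equiv1$&$\E[D^2]<\infty$&$\E[D^2]=\infty$\\\hline
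\end{tabular}\\[.3cm]
\caption{Overview of the results. The parameter $\kappa$ is given in Definition \ref{def:kappa}, $a_n$ is the largest mean degree of a connected set of $n$ vertices containing the root, $W=\log(1/\delta_0)$, and $D$ is the offspring distribution.}\label{table}
\end{table}

\subsection{The contact process: main definitions}
Throughout, $G=(V,E)$ is an infinite, connected, locally finite simple graph with a root $o$, and $d_v$ is the degree of $v$.

\begin{definition}[Contact process]\label{def:CP}
Let $\la>0$ and $\delta=(\delta_v)_{v\in V}\in(0,1]^V$. In the contact process $(\xi_t)_{t\ge0}$, the set $\xi_t\subseteq V$ consists of the infected vertices. An infected vertex $v$ becomes healthy at rate $\delta_v$. A healthy vertex becomes infected at rate $\la$ times its number of infected neighbors.
\end{definition}

We use the graphical construction of Section \ref{sec:graphical}, which defines the process on every locally finite graph. Recovery rates with any finite upper bound reduce to Definition \ref{def:CP} by a change of time scale.

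\begin{definition}[Critical values]
Start from $\xi_0=\{o\}$. The process \emph{survives globally} if $\P(\xi_t\neq\emptyset\text{ for all }t)>0$, and it \emph{survives locally} if $\P(o\in\xi_t\text{ for arbitrarily large }t)>0$. We write $\la_1$ and $\la_2$ for the infima of the rates $\la$ with global and with local survival, respectively.
\end{definition}

\subsection{Definition of the geometric parameter}
Let $\CS_n$ be the finite family of sets of $n$ vertices that contain $o$ and induce a connected subgraph. Let $\partial S$ be the set of vertices outside $S$ with a neighbor in $S$.

\begin{definition}[The parameter $\kappa$]\label{def:kappa}
For $S\in\CS_n$ put
\[
\kappa(S):=\max\Big\{\frac{|\partial S|}{n},\ \Big(\prod_{v\in S}\frac{d_v}{\delta_v}\Big)^{1/n}\Big\}.
\]
Further, let $\kappa_n:=\max_{S\in\CS_n}\kappa(S)$ and $\kappa:=\liminf_{n\to\infty}\kappa_n\in[1,\infty]$.
\end{definition}

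The condition in the abstract is equivalent to $\kappa<\infty$. One of our applications concerns the following version of a critical Galton-Watson tree conditioned to be infinite \cite{Kes86}.

\begin{definition}[Kesten's tree]
Let $D$ be a non-negative integer-valued random variable with $\E[D]=1$, and let $\P(D^\star=k)=k\P(D=k)$. Kesten's tree has an infinite spine $o=v_0,v_1,\dots$, whose vertices have iid numbers of children $D_0^\star,D_1^\star,\dots$ distributed as $D^\star$. One child of $v_i$ is $v_{i+1}$. The other children are the roots of independent Galton-Watson trees with offspring distribution $D$.
\end{definition}

\section{Results}\label{sec:results}

Our main theorem places both critical values between two powers of $1/\kappa$.

\begin{theorem}[Criterion for an extinction phase]\label{thm:main}
There are absolute constants $c,C>0$ such that, for every $G$ and every $\delta\in(0,1]^V$,
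\begin{itemize}
\item[(a)] $\la_1\ge 1/(2\e\kappa^2)$;
\item[(b)] $\la_2\le C\kappa^{-c}$.
\end{itemize}
In particular, $\la_1>0$ if $\kappa<\infty$, and $\la_1=\la_2=0$ if $\kappa=\infty$.
\end{theorem}

Part (a) says that $1/\kappa\le(2\e\la_1)^{1/2}$. Inserting this in (b) gives a statement in which the geometry no longer appears.

\begin{corollary}[The two thresholds vanish together]\label{cor:thresholds}
There are absolute constants $c,C>0$ such that $\la_1\le\la_2\le C\la_1^{c}$ for every $G$ and every $\delta\in(0,1]^V$.
\end{corollary}

On the $d$-regular tree, $\la_1$ is of order $1/d$ and $\la_2$ is at least of order $1/\sqrt d$ \cite{Pem92}, so the exponent in the corollary cannot exceed $1/2$. We have not tried to optimize it. Degree-penalized processes can have $\la_1=0<\la_2$ \cite{BKV}; by the corollary, no graph shows this behavior without penalization. The corollary also upgrades the conclusion of \cite{JLM26}: on a graph with vanishing percolation threshold, survival is local for every $\la>0$.

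For sparse graphs the criterion takes a simpler form.

\begin{corollary}[Trees and planar graphs]\label{cor:planar}
Let $G$ be a tree or, more generally, a planar graph, and let $\delta\equiv1$. Put $a_n:=\max_{S\in\CS_n}\frac1n\sum_{v\in S}d_v$. Then $\la_1>0$ if $\liminf_na_n<\infty$, and $\la_2=0$ otherwise.
\end{corollary}

\begin{example}[Both terms of $\kappa$ are needed]
Take $\delta\equiv1$ and the half-line $\{0,1,\dots\}$ with root $0$.
\begin{itemize}
\item[(i)] Attach $k2^k$ leaves to the vertex $2^k$, for every $k\ge1$. The second term in $\kappa(S)$ stays bounded, but $\kappa=\infty$.
\item[(ii)] Instead, make the vertex $2^k$ part of a clique of size $2^k$ whose other vertices are new. Now the first term stays bounded, and again $\kappa=\infty$.
\item[(iii)] With cliques of size $\lceil2^k/k\rceil$ we have $\kappa<\infty$, although $a_n\to\infty$. So Corollary \ref{cor:planar} does not extend to all graphs.
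\end{itemize}
\end{example}

We turn to random environments, where the degrees are bounded and only the recovery rates matter.

\begin{theorem}[Random recovery rates]\label{thm:env}
Let $G=\Z^d$ with $d\ge1$, let $(\delta_x)_{x\in\Z^d}$ be iid in $(0,1]$, and put $W:=\log(1/\delta_0)$.
\begin{itemize}
\item[(a)] If $\E[W^d]=\infty$, then $\la_2=0$ almost surely.
\item[(b)] If $\int_0^\infty\P(W>u)^{1/d}\,\mathrm du<\infty$, then $\la_1>0$ almost surely.
\end{itemize}
For $d=1$ the two conditions are complementary.
\end{theorem}

For $d=1$, part (b) is due to Liggett \cite{Lig91}. Newman and Volchan \cite{NV96} proved survival for all $\la>0$ when $u\P(W>u)\to\infty$, which does not cover, for instance, a tail of order $1/(u\log u)$. In higher dimensions Klein \cite{Kle94} proved extinction under a stronger moment assumption than that in (b). For $d\ge2$ a small gap remains between (a) and (b). Theorem \ref{thm:main} reduces it to a question about the linear growth of greedy lattice animals.

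Our last result is the critical counterpart of the exponential moment criterion of \cite{BNNS21,HD20}.

\begin{theorem}[Critical Galton-Watson trees]\label{thm:kesten}
Let $G$ be Kesten's tree with offspring distribution $D$, and let $\delta\equiv1$. Almost surely, $\la_1>0$ if $\E[D^2]<\infty$, and $\la_2=0$ if $\E[D^2]=\infty$.
\end{theorem}

\subsection{Background, discussion and outline of the methods}\label{sec:discussion}
We describe the steps in the order in which they appear, together with their sources.

\emph{Extinction through loop erasure (Section \ref{sec:extinction}).}
In \cite{BKV}, backtracking steps are erased from infection paths, and the penalty makes the total weight of the erased steps summable. Without a penalty that sum diverges around large stars. Here we erase as the process runs: every infection that would close a loop is ignored, and in exchange a vertex may not recover before its descendants. The result is a reversible chain of trees. When $G$ is itself a tree, chains of this kind were used by Puha \cite{Puh99} and by Bhamidi, Nam, Nguyen and Sly \cite{BNNS21}; see also \cite{KSV26}. This half of the proof is a short adaptation of those ideas.

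\emph{Traps of unequal depth add up (Section \ref{sec:chain}).}
M\'enard and Singh \cite{MS16} argue heuristically that two traps which can reinfect each other act as one trap, with the product of their lifetimes. We prove a lower bound of this form for any line of traps, with a total loss that is only linear in the length of the line. The linear loss is what makes Theorem \ref{thm:main} exact. The closest earlier result is Liggett's product criterion for survival in periodic environments on $\Z$ \cite{Lig92}; we need a finite-volume bound in discrete time. Our proof merges strongly linked sites and removes weak ones, as in the non-rigorous strong disorder renormalization of \cite{HIV03}. Representing a merged pair by a random subset is inspired by the intertwining argument of Athreya and Swart \cite{AS10}.

\emph{Every connected set contains a line of traps (Section \ref{sec:sets}).}
The rows of stars and the $k$-cores of \cite{BKV} are built from pieces of comparable size, which a general graph does not provide. Known lower bounds for general finite graphs, such as \cite{SV17}, assume $\la>\la_1(\Z)$. We show that for small $\la$ every vertex acts as a trap of depth of order $\log d_v$, even when neighborhoods overlap. A depth-first tour then arranges the traps on a line. The tour can pass through one hub many times, so we compare only the probabilities of missing a set, an idea that goes back to Kuulasmaa \cite{Kuu82}. The estimate for a single star is standard \cite{MVY13,BKV}.

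\emph{Further directions.}
We do not know whether Corollary \ref{cor:thresholds} holds with every exponent $c<1/2$. It would also be interesting to treat infection rates that vary from edge to edge and are not bounded below.

\textbf{Organization}: Section \ref{sec:prelim} contains the graphical construction and a comparison lemma. Theorem \ref{thm:main}(a) is proved in Section \ref{sec:extinction}. Sections \ref{sec:chain} and \ref{sec:sets} prepare the proof of Theorem \ref{thm:main}(b), which is completed in Section \ref{sec:survival}. Section \ref{sec:applications} proves Corollary \ref{cor:planar} and Theorems \ref{thm:env} and \ref{thm:kesten}.

\textbf{Notation}: Constants $c,C,c_0,C_0,\dots$ are positive and absolute, and those without a subscript may change from line to line. For a matrix $J$ and weights $w$ we write $J(A,B):=\sum_{i\in A,j\in B}J(i,j)$ and $w(A):=\sum_{v\in A}w_v$. We often use that $1-\e^{-x}\ge x/2$ for $x\in[0,1]$.

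\section{Preliminaries}\label{sec:prelim}

\subsection{Graphical construction}\label{sec:graphical}
Place \emph{recovery marks} at each vertex $v$ according to a Poisson process of rate $\delta_v$. For each ordered pair of neighbors $(u,v)$, place \emph{arrows} from $u$ to $v$ according to a Poisson process of rate $\la$. All these processes are independent. An \emph{infection path} moves forward in time, meets no recovery mark, and changes its vertex finitely many times, always along an arrow. Then $\xi_t$ is the set of vertices $v$ such that an infection path leads from $\xi_0\times\{0\}$ to $(v,t)$.

Vertex-disjoint subgraphs, and disjoint time intervals, use independent parts of the construction. Deleting marks destroys no infection path. Hence lower bounds on the spread of the infection that hold for $\delta\equiv1$ hold for all $\delta\in(0,1]^V$.

\subsection{Comparison with oriented percolation}
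Let $I$ be a countable set of \emph{sites}, and let $J_0,J_1,\dots$ be finitely supported non-negative matrices on $I$. In the associated percolation model, the bond from $(i,k)$ to $(j,k+1)$ is open with probability $1-\e^{-J_k(i,j)}$, independently of the other bonds. We write $(A,k)\Rightarrow(B,l)$ if an open path leads from $A\times\{k\}$ to $B\times\{l\}$.

\begin{lemma}[Comparison through avoidance probabilities]\label{lem:comparison}
Let $(\eta_k)_{k\ge0}$ be random subsets of $I$, adapted to a filtration $(\CF_k)$. Suppose that $\eta_0$ contains a deterministic set $A$, and that
\begin{equation}\label{eq:avoid}
\P(\eta_{k+1}\cap B=\emptyset\mid\CF_k)\le\e^{-J_k(\eta_k,B)}\qquad\text{for all }k\ge0\text{ and }B\subseteq I.
\end{equation}
Then $\P(\eta_k=\emptyset\text{ for some }k\le l)\le\P\big((A,0)\not\Rightarrow(I,l)\big)$ for every $l\ge0$.
\end{lemma}

\begin{proof}
Condition \eqref{eq:avoid} is vacuous when $\eta_k=\emptyset$. So we may redefine the process to stay empty once it is empty. It then suffices to show, by induction on $l$, that $\P(\eta_l\cap B=\emptyset)\le\P((A,0)\not\Rightarrow(B,l))$ for all $B$. This is clear for $l=0$.

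Take the percolation independent of $(\eta_k)$, and let $\hat B$ be the set of sites $i$ with an open bond from $(i,l)$ into $B\times\{l+1\}$. A fixed set $A'$ misses $\hat B$ with probability $\e^{-J_l(A',B)}$, and $\hat B$ is independent of the earlier bonds. By \eqref{eq:avoid} and the induction hypothesis,
\[
\P(\eta_{l+1}\cap B=\emptyset)\le\P(\eta_l\cap\hat B=\emptyset)\le\P\big((A,0)\not\Rightarrow(\hat B,l)\big)=\P\big((A,0)\not\Rightarrow(B,l+1)\big).\qedhere
\]
\end{proof}

\begin{observation}[Averaging]\label{obs:average}
If the inequality in \eqref{eq:avoid} holds for each of finitely many matrices, then it holds for their average, since a minimum is at most a geometric mean. No independence between the estimates is needed.
\end{observation}

\section{Extinction proof via loop erasure}\label{sec:extinction}

Let $\CT_n$ be the set of subtrees of $G$, not necessarily induced, that contain $o$ and have $n$ vertices. We root them at $o$. Fix $n\ge2$.

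\begin{construction}[The loop-erased infection tree]\label{con:tree}
Start from the tree with the single vertex $o$, and update it as follows.
\begin{itemize}
\item At an arrow from a vertex $u$ in the tree to a vertex $v$ outside it, attach $v$ as a child of $u$.
\item At a recovery mark of a tree vertex without children, delete that vertex.
\end{itemize}
All other arrows and marks are ignored. Stop when the tree is empty or belongs to $\CT_n$.
\end{construction}

This is a Markov chain with finitely many states, and it stops almost surely. Up to that time the tree contains every infection path from $(o,0)$. Indeed, when the path jumps from a tree vertex to $v$, the vertex $v$ is in the tree right after the jump, and it cannot leave without a recovery mark. So the contact process dies out if the tree becomes empty.

\begin{lemma}[Probability of a large tree]\label{lem:large-tree}
The chain stops in $\CT_n$ with probability at most $n\la^{n-1}(2\e\kappa_n^2)^n$.
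\end{lemma}

\begin{proof}
For $T\in\CT_k$ put $\mu(T):=\la^{k-1}\prod_{v\in T}\delta_v^{-1}$. For every childless $v\in T$, join the states $T$ and $T-v$ by a conductance $\mu(T)\delta_v$. If $T-v$ is not empty, this equals $\mu(T-v)\la$. Hence the jump chain of Construction \ref{con:tree} is the random walk on this finite network.

The empty tree has a single neighbor, $\{o\}$, joined to it by conductance $1$. The probability in question is therefore the effective conductance between the empty tree and $\CT_n$, see \cite[Chapter 2]{LP16}. It is at most the total conductance of the edges entering $\CT_n$, and so at most $n\sum_{T\in\CT_n}\mu(T)$.

A tree with vertex set $S$ is determined by the parents of its non-root vertices, so there are at most $\prod_{v\in S}d_v$ such trees. Thus $\sum_{T\in\CT_n}\mu(T)\le\la^{n-1}\kappa_n^n|\CS_n|$. To bound $|\CS_n|$ we use the classical percolation argument. In site percolation with parameter $q=1/(1+\kappa_n)$, the cluster of $o$ equals a given $S\in\CS_n$ with probability
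\[
q^n(1-q)^{|\partial S|}\ge(1+\kappa_n)^{-n}(1+1/\kappa_n)^{-\kappa_nn}\ge(2\e\kappa_n)^{-n}.
\]
These events are disjoint, so $|\CS_n|\le(2\e\kappa_n)^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
The bound of Lemma \ref{lem:large-tree} dominates the survival probability for every $n$. If $2\e\kappa^2\la<1$, it tends to zero along any subsequence with $\kappa_n\to\kappa$.
\end{proof}

\section{Lines of traps: long survival via merging and decimation}\label{sec:chain}

This section concerns oriented percolation only.

\begin{definition}[Line of traps]
A \emph{line} has sites $1,\dots,m$ with \emph{depths} $\beta_i\in[0,\infty)$, and links $e=\{i,i+1\}$ with integer \emph{costs} $z_e\ge3$. The vertical bond from $(i,k)$ to $(i,k+1)$ is closed with probability $\e^{-\beta_i}$. For $e=\{i,j\}$, the bond from $(i,k)$ to $(j,k+1)$ is open with probability $p_e:=2^{-z_e}$. All bonds are independent. We write $u(t)$ for the probability that no open path leads from time $0$ to time $t$.
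\end{definition}

\begin{proposition}[Depths add up]\label{prop:line}
For every line and every integer $t\ge1$,
\[
u(t)\le t\exp\Big(-\sum_i\beta_i+160\sum_ez_e\Big).
\]
\end{proposition}

We compare $R:=100$ steps of the line with one step of a simpler line. Call a site \emph{strong} if $\beta_i\ge20$, and \emph{weak} otherwise. The induction runs over the integer
\[
\Psi:=\sum_e(z_e+9).
\]

\subsection{The renormalized line}

\begin{construction}\label{con:RG}
Suppose that $m\ge2$ and that the sites $1$ and $m$ are strong. A \emph{gap} is the stretch between two consecutive strong sites $i<j$, and its length is $j-i$. A gap is \emph{tight} if it consists of one link of cost $3$.

\emph{Step 1. Merging.} Select either the tight gaps with an even left end or those with an odd left end, whichever are more numerous. The two ends of a selected gap form a \emph{pair}. The pairs are disjoint.

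\emph{Step 2. Decimation.} A gap of length $k$ with $2\le k<R$ forms a single \emph{segment}. For a gap of length $k\ge R$, write $k=a+qR+a'$ with $q=\lfloor(k-2)/R\rfloor$ and $1\le a,a'\le R-1$. Cut it into consecutive segments of lengths $a,R,\dots,R,a'$, and call the weak sites at the cuts \emph{retained}. In both cases there are at most $k/2$ segments. A segment with a strong end has length at most $R-1$, and every other segment has length exactly $R$.

\emph{Step 3. New sites.} The sites of the new line, called \emph{blocks}, are the following sets in their natural order.
\begin{itemize}
\item Each pair $I=\{i,i+1\}$, with depth $\beta'_I:=\beta_i+\beta_{i+1}-40$.
\item Each unpaired strong site $I=\{i\}$, with depth $\beta'_I:=\beta_i-20$.
\item Each retained site $I=\{i\}$, with depth $\beta'_I:=0$.
\end{itemize}
Blocks of the first two kinds are called \emph{solid}.

\emph{Step 4. New links.} An unselected gap of length one and cost $z$ becomes a link of cost $\max(3,z-1)$. A segment becomes a link of cost $7+\sum z_e$, where the sum runs over the links of the segment. We write $p'_{II'}$, $u'(t)$ and $\Psi'$ for the quantities of the new line.
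\end{construction}

\begin{claim}[Bookkeeping]\label{claim:book}
We have $\Psi'\le\Psi-(m-1)$ and $\sum_I\beta'_I\ge\sum_i\beta_i-40(m-1)$.
\end{claim}

\begin{proof}
A gap of length $k\ge2$ contributes $\sum z_e+9k$ to $\Psi$, and at most $\sum z_e+16\cdot k/2$ to $\Psi'$. The contribution of a gap of length one that is not tight drops by $1$. At least half of the tight gaps disappear, each saving $12$, and the others are unchanged. So the total drop is at least the number of links, which is $m-1$. Each site loses at most $20$ in depth, and $20m\le40(m-1)$.
\end{proof}

\subsection{Comparison of the two lines}
We represent each block $I$ by a non-empty random set $X_I\subseteq I$. These sets are independent of each other and of all bonds. If $|I|=1$, then $X_I=I$. If $I$ is a pair, then $X_I=I\setminus\{i\}$ with probability $4R\e^{-\beta_i}$ for each $i\in I$, and $X_I=I$ otherwise. Note that $4R\e^{-20}<10^{-6}$.

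\begin{claim}[Staying in a block]\label{claim:stay}
Let $I$ be a solid block and $B$ a set of sites that meets $I$. Put
\[
f_I:=\max\big\{\tfrac12\e^{-\beta'_I},\ \P(X_I\cap B=\emptyset)\big\}.
\]
The probability that no open path inside $I$ leads from $X_I\times\{0\}$ to $B\times\{R\}$ is at most $f_I/2$.
\end{claim}

\begin{proof}
Call a site $i$ \emph{broken} if one of its first $R$ vertical bonds is closed. This has probability at most $R\e^{-\beta_i}$. If $I=\{i\}$, failure requires $i$ to be broken, and $R\e^{-\beta_i}\le\e^{-\beta'_I}/4$.

Let $I=\{i,j\}$ be a pair. If $I\subseteq B$, failure requires each of the two sites to be broken or absent from $X_I$. They are never both absent, so the probability is at most $9R^2\e^{-\beta_i-\beta_j}\le\e^{-\beta'_I}/4$.

Suppose finally that $B\cap I=\{i\}$. If we fail and $i$ is not broken, then $X_I=\{j\}$, and either $j$ is broken or all $R$ bonds from $j$ to $i$ are closed. So the failure probability is at most
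\[
R\e^{-\beta_i}+4R\e^{-\beta_i}\big(R\e^{-20}+(7/8)^R\big)\le2R\e^{-\beta_i}=\tfrac12\P(X_I\cap B=\emptyset).\qedhere
\]
\end{proof}

\begin{claim}[Moving to the next block]\label{claim:move}
Let $I,I'$ be consecutive blocks, in either order, and let $j\in I'$. With probability at least $4p'_{II'}$, an open path leads from $X_I\times\{0\}$ to $(j,R)$ inside the smallest interval containing $I\cup I'$.
\end{claim}

\begin{proof}
Suppose first that the blocks are separated by a gap of length one with link probability $p$. Then $4p'_{II'}=\min(1/2,8p)$. It suffices that the following independent events occur.
\begin{itemize}
\item $X_I=I$, and no site of $I\cup I'$ is broken. This has probability at least $0.99$.
\item In one of the first $50$ steps, the bond from $I$ to $I'$ is open. This has probability at least $1-\e^{-50p}\ge0.6\min(1,50p)$.
\item If $j$ is the far site of a pair, then in one of the last $50$ steps the bond from the near site to $j$ is open. This has probability at least $1-(7/8)^{50}\ge0.99$.
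\end{itemize}
The product of these bounds is at least $\min(1/2,8p)$.

Suppose now that the blocks are separated by a segment. Require $X_I=I$, which has probability at least $1/2$, and prescribe one path. It crosses the links of the segment in consecutive steps. If necessary, it also crosses the internal link of $I'$, at the price of a factor $1/8$. It spends all remaining steps at a strong end of the segment, at the price of a factor no smaller than $1/2$. The segment lengths in Step 2 make this possible in exactly $R$ steps. The probability is at least $2^{-5}\prod p_e=4p'_{II'}$.
\end{proof}

\begin{lemma}[The new line dies sooner]\label{lem:RG}
For all $t\ge1$ we have $u(Rt)\le u'(t)$.
\end{lemma}

\begin{proof}
Let $\Gamma(A)$ be the set of sites reached from $A$ in $R$ steps of the old line. Let $\Gamma'(\CA)$ be the set of blocks reached from a set of blocks $\CA$ in one step of the new line, and let $X(\CA):=\bigcup_{I\in\CA}X_I$. Take these three random maps independent. We first show that, for all $\CA$ and all sets of sites $B$,
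\begin{equation}\label{eq:intertwine}
\P\big(\Gamma X(\CA)\cap B=\emptyset\big)\le\P\big(X\Gamma'(\CA)\cap B=\emptyset\big).
\end{equation}
Let $\CB$ be the set of blocks that meet $B$, and let $\CC$ be the set of solid blocks in $\CA\cap\CB$. Let $\CE$ be the set of ordered couples $(I,I')$ of consecutive blocks with $I\in\CA\setminus\CC$ and $I'\in\CB\setminus\CC$.

Bonds entering different blocks are independent. So the right-hand side of \eqref{eq:intertwine} equals
\[
\prod_{I\in\CB}\P\big(I\notin\Gamma'(\CA)\text{ or }X_I\cap B=\emptyset\big).
\]
The factor of $I\in\CC$ is at least $f_I$, because $\P(I\notin\Gamma'(\CA))\ge(7/8)^2\e^{-\beta'_I}$. A block $I'\in\CB\setminus\CC$ lies outside $\CA$ or has depth $0$, so it is not reached by a vertical bond. Its factor is therefore at least $\prod(1-p'_{II'})$, where $I$ runs over its neighbors in $\CA$. Each $I\in\CC$ occurs at most twice in these products, and $(7/8)^2\ge1/2$. Hence
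\begin{equation}\label{eq:rhs}
\P\big(X\Gamma'(\CA)\cap B=\emptyset\big)\ge\prod_{I\in\CC}\frac{f_I}2\prod_{(I,I')\in\CE}(1-p'_{II'}).
\end{equation}

Split $\CE$ into four classes, according to the direction of $(I,I')$ and the parity of the position of its link in the new line. One class $\CE_0$ satisfies $\prod_{\CE_0}(1-p'_{II'})^4\le\prod_{\CE}(1-p'_{II'})$. The intervals spanned by the couples in $\CE_0$ are disjoint from each other and from the blocks in $\CC$. By independence and Claims \ref{claim:stay} and \ref{claim:move},
\[
\P\big(\Gamma X(\CA)\cap B=\emptyset\big)\le\prod_{I\in\CC}\frac{f_I}2\prod_{(I,I')\in\CE_0}(1-4p'_{II'}).
\]
Since $1-4p\le(1-p)^4$, this and \eqref{eq:rhs} prove \eqref{eq:intertwine}.

Now take independent copies $\Gamma_1,\dots,\Gamma_t$ and $\Gamma'_1,\dots,\Gamma'_t$, and let $\CA_0$ be the set of all blocks. Put
\[
Y_s:=\Gamma_t\cdots\Gamma_{s+1}X\Gamma'_s\cdots\Gamma'_1(\CA_0),\qquad0\le s\le t.
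\]
For $s<t$, condition on $\CA=\Gamma'_s\cdots\Gamma'_1(\CA_0)$ and on $B=\{i:\Gamma_t\cdots\Gamma_{s+2}(\{i\})\ne\emptyset\}$. Then \eqref{eq:intertwine} gives $\P(Y_s=\emptyset)\le\P(Y_{s+1}=\emptyset)$. As the sets $X_I$ are never empty,
\[
u(Rt)\le\P(Y_0=\emptyset)\le\P(Y_t=\emptyset)=u'(t).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:line}]
Since $\Psi\le4\sum_ez_e$, it suffices to prove that $u(t)\le t\exp(-\sum_i\beta_i+40\Psi)$. We use induction on $\Psi$. If $\Psi=0$, then $m=1$, and this is a union bound.

Let $m\ge2$. If an end site is weak, delete it. This can only increase $u(t)$. It lowers $\Psi$ by at least $12$ and the total depth by less than $20$, so the induction hypothesis gives the bound. If both end sites are strong, apply Construction \ref{con:RG}. Then $u(t)\le u(Rt)\le u'(t)$ by Lemma \ref{lem:RG}, and the bound follows from Claim \ref{claim:book} and the induction hypothesis.
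\end{proof}

\section{Connected sets: stars and high degrees form a line of traps}\label{sec:sets}

Throughout this section $\la\le1$ and $S\in\CS_n$, and we put $\alpha:=10^{-7}\la^3$. We borrow the word ``infested'' from \cite{MVY13,BKV}.

\begin{definition}[Cells]
A \emph{cell structure} on $S$ is a family of disjoint sets $L_v\subseteq\partial S$, $v\in S$, where $L_v$ consists of neighbors of $v$ and is either empty or of size at least $C_0/\la^2$. The \emph{cell} of $v$ is the star with center $v$ and leaves $L_v$. It is \emph{infested} if at least $\max(1,\lceil\la|L_v|/1000\rceil)$ of its vertices are infected.
\end{definition}

If $L_v=\emptyset$, the cell is infested exactly when $v$ is infected. The constant $C_0$ is fixed by the next claim, which is proved in the Appendix.

\begin{claim}[A single cell]\label{claim:star}
There are $c_0,C_0>0$ such that the process restricted to a cell has the following properties.
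\begin{itemize}
\item[(a)] If the cell is infested at time $0$, its center is infected at time $1$ with probability at least $\la/20$.
\item[(b)] If the center is infected at time $0$, the cell is infested at time $1$ with probability at least $1/20$.
\item[(c)] If the cell is infested at time $0$, it is infested at time $3$ with probability at least $1-\exp(-c_0\la^2|L_v|)$.
\end{itemize}
\end{claim}

The goal of the section is the following estimate, which has the form \eqref{eq:avoid}.

\begin{proposition}[The line of traps of a set]\label{prop:set}
There exist a cell structure on $S$, a sequence $x_1,\dots,x_{2n}$ in $S$ with $x_1=x_{2n}=o$, and numbers $\omega_i\ge0$ satisfying
\begin{equation}\label{eq:omega}
\sum_{i=1}^{2n}\omega_i\ge n\big(c_1\log\kappa(S)-C_1\log(\e/\la)\big),
\end{equation}
with the following property. Let $\eta(t)$ be the set of indices $i$ such that the cell of $x_i$ is infested at time $t$, and let
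\[
J^S(i,j):=\tfrac\alpha2\ind_{\{|i-j|\le1\}}+\omega_i\ind_{\{i=j\}}.
\]
Then $\P(\eta(3)\cap B=\emptyset)\le\e^{-J^S(\eta(0),B)}$ for every initial configuration and every $B\subseteq\{1,\dots,2n\}$.
\end{proposition}

We construct the traps in Section \ref{sec:traps} and the links in Section \ref{sec:links}. Both use one elementary bound. Say that a vertex $u$ \emph{relays} from $A$ to $B$ in a time interval if the interval contains an arrow from $A$ to $u$ and a later arrow from $u$ to $B$, with no recovery mark at $u$ between them.

\begin{claim}[Relaying through a hub]\label{claim:relay}
Let $A$ and $B$ each consist of at least $k\ge1$ neighbors of $u$. In an interval of length $t\le1$, the vertex $u$ fails to relay from $A$ to $B$ with probability at most $\exp(-k\la^2t^2/48)$. For $k=1$, the same bound holds if the two arrows must lie on opposite sides of the midpoint of the interval.
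\end{claim}

\begin{proof}
Cut the interval into $k$ equal slots. In each slot ask for no mark at $u$, an arrow from $A$ in the first half, and an arrow to $B$ in the second half. These $k$ trials are independent, and each succeeds with probability at least $\e^{-1}(1-\e^{-\la t/2})^2\ge\la^2t^2/48$.
\end{proof}

\subsection{The traps}\label{sec:traps}
A vertex of degree $d$ with private neighbors is reinfected after a recovery, except with a probability that is polynomially small in $d$. The next lemma shows that such bounds multiply over many vertices even when neighbors are shared.

We use Finner's inequality \cite{Fin92} in the following form. Let finitely many non-negative functions $\phi_u$ depend on independent random variables, with each variable entering exactly $d$ of the functions. Then $\E[\prod_u\phi_u]\le\prod_u\E[\phi_u^d]^{1/d}$.

\begin{lemma}[High degrees with shared neighbors]\label{lem:degrees}
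Let $H$ be a finite bipartite subgraph of $G$ with one side $A$, and suppose that every vertex of $A$ has degree $d\ge1$ in $H$. For the process restricted to $H$ and started from $A$,
\[
\P(\xi_3\cap A=\emptyset)\le\big(7000(\la^2d)^{-1/20}\big)^{|A|}.
\]
\end{lemma}

\begin{proof}
We may assume that $\delta\equiv1$ and that $y:=\la^2d\ge1$. Put
\[
\eps:=1/\lceil y^{1/5}\rceil,\qquad\theta:=2\eps^{1/4}+\exp(-y\eps^4/144).
\]
Since $\frac12y^{-1/5}\le\eps\le y^{-1/5}$ and $\e^{-x}\le1/x$, we have $\theta\le2306\,y^{-1/20}$.

\emph{Step 1. One mark per vertex.} Fix $A_1\subseteq A$, and condition on every $v\in A_1$ having exactly one mark in $[0,\eps]$. The marks are then at times $\eps U_v$, where the $U_v$ are independent and uniform on $[0,1]$. We claim that, with conditional probability at least $1-\theta^{|A_1|}$, an infection path avoiding $A\setminus A_1$ leads from $A_1\times\{0\}$ to $A_1\times\{\eps\}$.

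Let $u$ be a vertex of the other side of $H$, with $r=r_u\ge1$ neighbors in $A_1$. Let $\phi_u$ be the probability, given $(U_v)$, that there is no such path of the form $v\to u\to v'$. Given $(U_v)$, these events are independent for different $u$. We find a random variable $\Delta$ with
\begin{equation}\label{eq:Delta}
\phi_u\le\exp(-r\la^2\eps^2\Delta^2/144)\qquad\text{and}\qquad\P(\Delta\le\eps)\le(2\eps^{1/4})^r.
\end{equation}

If $r=1$ and the neighbor is $v$, take $\Delta:=\min(U_v,1-U_v)$. Claim \ref{claim:relay} with $k=1$, applied to the interval of length $\eps\Delta$ centered at the mark of $v$, gives the first bound. The second holds because $\P(\Delta\le\eps)\le2\eps$.

If $r\ge2$, let $U_{(1)}<\dots<U_{(r)}$ be the values at the neighbors of $u$. Put $k:=\lceil r/3\rceil$ and $\Delta:=U_{(r+1-k)}-U_{(k)}$. Throughout the interval $(\eps U_{(k)},\eps U_{(r+1-k)})$, there are $k$ neighbors whose mark is still to come and $k$ neighbors whose mark has passed. A relay from the former to the latter produces the required path, so Claim \ref{claim:relay} gives the first bound. Next, $\Delta$ is a sum of $q:=r+1-2k$ uniform spacings, so it has the law of $U_{(q)}$. We have $q\ge r/4$: this is immediate for $r=2,3$, and follows from $q\ge(r-1)/3$ for $r\ge4$. Thus $\P(\Delta\le\eps)\le\binom rq\eps^q\le2^r\eps^{r/4}$.

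By \eqref{eq:Delta},
\[
\E[\phi_u^d]\le(2\eps^{1/4})^{r}+\exp(-ry\eps^4/144)\le\theta^{r}.
\]
Each $U_v$ enters exactly $d$ of the functions $\phi_u$, and $\sum_ur_u=d|A_1|$. Finner's inequality gives $\E[\prod_u\phi_u]\le\theta^{|A_1|}$, as claimed.

\emph{Step 2. One short time step.} Let $A'\subseteq A$. If no infection path leads from $A'\times\{0\}$ to $A'\times\{\eps\}$, then every vertex of $A'$ has a mark in $[0,\eps]$. A vertex has exactly one mark with probability at most $\eps$, and more than one with probability at most $\eps^2$. Summing over the set $A_1$ of vertices with exactly one mark, we bound the probability that there is no such path by
\[
\sum_{A_1\subseteq A'}(\eps\theta)^{|A_1|}\eps^{2|A'\setminus A_1|}=\rho^{|A'|},\qquad\rho:=\eps(\theta+\eps).
\]

\emph{Step 3. Iteration.} We show that $\P(\xi_3\cap A=\emptyset)\le(3\rho/\eps)^{|A|}$, for which we may assume $\rho<1$. Put $\eta_k:=A\cap\xi_{k\eps}$. Step 2 with $A'=\eta_k\cap B$ gives \eqref{eq:avoid} for the diagonal matrix with entries $\log(1/\rho)$. In the associated percolation the $|A|$ columns are independent, and each contains a closed bond among its first $3/\eps$ bonds with probability at most $3\rho/\eps$. Lemma \ref{lem:comparison} gives the bound. Finally, $3\rho/\eps=3(\theta+\eps)\le7000\,y^{-1/20}$.
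\end{proof}

\begin{lemma}[Total depth of the traps]\label{lem:weights}
There are a cell structure on $S$ and weights $w_v\ge0$ with $w(S)\ge n(c\log\kappa(S)-C\log(\e/\la))$ such that the following holds for every $A\subseteq S$. If the cells of $A$ are infested at time $0$, then the probability that none of them is infested at time $3$ is at most $\e^{-w(A)}$.
\end{lemma}

\begin{proof}
One of the three numbers
\[
\log\frac{|\partial S|}n,\qquad\frac2n\sum_{v\in S}\log\frac1{\delta_v},\qquad\frac2n\sum_{v\in S}\log d_v
\]
is at least $\log\kappa(S)$. We give a construction for each.

\emph{Large boundary.} Assign each vertex of $\partial S$ to one of its neighbors in $S$. Let $L_v$ be the set assigned to $v$ if it has size at least $C_0/\la^2$, and the empty set otherwise. The cells are disjoint, so by Claim \ref{claim:star}(c) we may take $w_v:=c_0\la^2|L_v|$. Using $x\ge\log x$, we get
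\[
w(S)\ge c_0(\la^2|\partial S|-C_0n)\ge c_0n\big(\log(|\partial S|/n)-2\log(1/\la)-C_0\big).
\]

\emph{Slow recovery.} Take all $L_v$ empty. A vertex $v$ has a mark in $[0,3]$ with probability at most $3\delta_v$. So we may take $w_v:=\max(0,\log(1/(3\delta_v)))$.

\emph{High degrees.} Again take all $L_v$ empty, and put $j_v:=\lfloor\log_4d_v\rfloor$. Label the vertices of $S\cup\partial S$ independently, using label $j\ge0$ with probability $2^{-j-1}$. Call $v\in S$ \emph{served} if $j_v\ge1$, if $v$ has label $0$, and if at least $2^{j_v-1}$ of its neighbors have label $j_v$. The number of such neighbors dominates a binomial variable with parameters $4^{j_v}$ and $2^{-j_v-1}$. Its mean $2^{j_v-1}$ is an integer, and hence a median. So a vertex with $j_v\ge1$ is served with probability at least $1/4$. We can therefore fix a labeling with
\begin{equation}\label{eq:served}
\sum_{v\text{ served}}j_v\ge\frac14\sum_{v\in S}j_v.
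\end{equation}
For $j\ge1$, form a bipartite graph $H_j$ by joining each served $v$ with $j_v=j$ to exactly $2^{j-1}$ of its neighbors with label $j$. The graphs $H_j$ are vertex-disjoint. Put
\[
w_v:=\max\big(0,\tfrac1{20}\log(\la^22^{j_v-1})-\log7000\big)
\]
for served $v$, and $w_v:=0$ otherwise. Given $A$, apply Lemma \ref{lem:degrees} inside each $H_j$ to the served vertices of $A$ with positive weight. By independence, the resulting bounds multiply to $\e^{-w(A)}$. By \eqref{eq:served},
\[
w(S)\ge\frac1{160}\sum_{v\in S}\log d_v-Cn\log(\e/\la).\qedhere
\]
\end{proof}

\subsection{The links}\label{sec:links}
Fix a spanning tree of $S$, rooted at $o$. The \emph{family} $F_u$ consists of $u$ and its children. The \emph{tour} of $u$ is defined recursively: it lists $u$, then the tours of its children one after another, and then $u$ again. Let $x_1,\dots,x_{2n}$ be the tour of $o$.

Every vertex of $S$ appears in this tour exactly twice. Consecutive entries are equal, or parent and child, or siblings, so they lie in a common family. For $A,B\subseteq S$ put
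\[
N(A,B):=\big|\{(i,j):|i-j|\le1,\ x_i\in A,\ x_j\in B\}\big|.
\]

\begin{lemma}[Spreading along the tour]\label{lem:links}
Fix any cell structure, and let $A,B\subseteq S$. If the cells of $A$ are infested at time $0$, then the probability that no cell of $B$ is infested at time $3$ is at most $\e^{-\alpha N(A,B)}$.
\end{lemma}

\begin{proof}
We may assume that $\delta\equiv1$. Put $k_u:=\min(|A\cap F_u|,|B\cap F_u|)$. Among the index pairs with $|i-j|\le1$, a given vertex is $x_i$ in at most six and $x_j$ in at most six. Hence
\begin{equation}\label{eq:N}
N(A,B)\le6\sum_{u\in S}k_u.
\end{equation}

Fix $u$ with $k_u\ge1$. Inside $F_u$, couple each vertex of $A\cap B$ with itself, and match as many vertices of $A\setminus B$ as possible to distinct vertices of $B\setminus A$. This gives $k_u$ couples $(a,b)\in A\times B$, no two of which share a vertex. Call $(a,b)$ \emph{ready} if
\begin{itemize}
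\item the process restricted to the cell of $a$ has $a$ infected at time $1$;
\item $a$ and $b$ have no marks in $[1,2]$;
\item the process restricted to the cell of $b$, started from $\{b\}$ at time $2$, makes that cell infested at time $3$.
\end{itemize}
By Claim \ref{claim:star}(a),(b), the couples are ready independently, each with probability at least $\la\e^{-2}/400\ge\la/3000$.

Suppose that $k_u\ge2$. At least $k_u/2$ couples avoid $u$; let $Y$ of these be ready. A cell of $B$ is infested at time $3$ if, during $[1,2]$, the vertex $u$ relays from the first members of these ready couples to their second members. The marks and arrows used for relaying are independent of their readiness. By Claim \ref{claim:relay}, the attempt fails with probability at most
\[
\E\big[\e^{-\la^2Y/48}\big]\le\Big(1-\frac\la{3000}\cdot\frac{\la^2}{96}\Big)^{k_u/2}\le\e^{-12\alpha k_u}.
\]

Suppose that $k_u=1$. We ask that the couple $(a,b)$ is ready and that $u$ has no mark in $[1,2]$. We also ask for an arrow from $a$ to $u$ in $[1,3/2]$ if $a\ne u$, and an arrow from $u$ to $b$ in $[3/2,2]$ if $b\ne u$. This has probability at least $(\la/3000)(\la^2/48)\ge12\alpha$, so the same bound holds.

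The attempt at $u$ uses only the cells of $F_u$ and the tree edges inside $F_u$. The families of the vertices in even generations are disjoint, and so are those of the vertices in odd generations. One of these two classes carries at least half of $\sum_uk_u$. All attempts in that class fail with probability at most $\exp(-6\alpha\sum_uk_u)$, and \eqref{eq:N} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:set}]
Take the cells and weights of Lemma \ref{lem:weights} and the tour above, and put $\omega_i:=w_{x_i}/4$. Then $\sum_i\omega_i=w(S)/2$, which gives \eqref{eq:omega}.

Lemma \ref{lem:links}, applied to the vertices indexed by $\eta(0)$ and by $B$, gives the required inequality for the matrix $\alpha\ind_{\{|i-j|\le1\}}$. Lemma \ref{lem:weights}, applied to the vertices indexed by $\eta(0)\cap B$, gives it for the matrix $2\omega_i\ind_{\{i=j\}}$, because each vertex has two indices. The average of these two matrices is $J^S$, so Observation \ref{obs:average} applies.
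\end{proof}

\section{Proof of local survival: passing from scale to scale}\label{sec:survival}

\begin{proposition}\label{prop:survival}
There is an absolute constant $C_\star$ such that the process survives locally whenever $\la\le1$ and $\kappa>(\e/\la)^{C_\star}$.
\end{proposition}

\begin{proof}
Let $z$ be the smallest integer such that $p:=2^{-z}\le1-\e^{-\alpha/6}$. Then $3\le z\le C\log(\e/\la)$. For all $n\ge n_0$, with $n_0$ large, choose $S_n\in\CS_n$ with $\kappa(S_n)\ge(\e/\la)^{C_\star}$, and apply Proposition \ref{prop:set} to it. By \eqref{eq:omega}, we can fix the absolute constant $C_\star$ so that for each of these sets
\begin{equation}\label{eq:deep}
\sum_i\omega_i\ge1200\,zn.
\end{equation}
The sets $S_n$ and their cells may overlap in any way.

\emph{Step 1. One percolation model for all scales.} Take consecutive disjoint intervals of integers $I_{n_0},I_{n_0+1},\dots$ with $|I_n|=2n$, and use $I_n$ to index the tour of $S_n$. Each site thus has a cell. Put $T_n:=p^{-20n}$. For $T_n\le k<T_{n+1}$, let $\eta_k$ be the set of sites in $I_{n_0}\cup\dots\cup I_{n+1}$ whose cell is infested at time $3k$.

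For such $k$, Proposition \ref{prop:set} gives the inequality in \eqref{eq:avoid} for $J^{S_n}$ on $I_n$, and also for $J^{S_{n+1}}$ on $I_{n+1}$. The last cell of $I_n$ and the first cell of $I_{n+1}$ both have center $o$. If the former is infested, then by Claim \ref{claim:star}(a),(b) the latter is infested three time units later with probability at least $\la\e^{-1}/400\ge\alpha$. So the inequality also holds for the matrix with a single entry $\alpha$, from the last site of $I_n$ to the first site of $I_{n+1}$.

Let $J_k$ be the average of these three matrices. By Observation \ref{obs:average}, \eqref{eq:avoid} holds for all $k\ge T_{n_0}$. Between times $T_n$ and $T_{n+1}$, the associated percolation has the following properties.
\begin{itemize}
\item Each vertical or nearest-neighbor bond inside $I_n$ or inside $I_{n+1}$ is open with probability at least $p$. So is the bond from $I_n$ to $I_{n+1}$.
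\item Each vertical bond at $i\in I_n\cup I_{n+1}$ is closed with probability at most $\e^{-\omega_i/3}$.
\end{itemize}

\emph{Step 2. A long path at each scale.} Let $\mathcal V_n$ be the event that an open path inside $I_n$ leads from time $T_{n-1}$ to time $T_{n+1}$. For $n=n_0$, let the path start at time $T_{n_0}$. Apply Proposition \ref{prop:line} with depths $\omega_i/3$ and all costs equal to $z$. By \eqref{eq:deep},
\[
\P(\mathcal V_n^c)\le T_{n+1}\exp(-400zn+320zn)\le\e^{-40zn}.
\]

\emph{Step 3. Switching to the next scale.} Write $I_n=[a,a']$ and $I_{n+1}=[a'+1,a'']$, so that $a''-a=4n+1$. For a time $s$, consider the three diagonals
\[
D_h:=\{(i,s+h+i-a):a\le i\le a''\},\qquad h=0,1,2.
\]
We say that there is a \emph{ramp} at $s$ if all bonds along these diagonals are open, and so are the two vertical bonds at $a'$ that lead from $D_0$ to $D_1$ and from $D_1$ to $D_2$. A ramp uses $12n+5\le17n$ bonds and $4n+3\le7n$ time steps. Let $\mathcal R_n$ be the event that $[T_n,T_{n+1}]$ contains a ramp. There is room for at least $T_n/(7n)$ independent trials, so
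\[
\P(\mathcal R_n^c)\le\exp\big(-p^{-3n}/(7n)\big).
\]

Let $\pi$ be an open path that stays in $[a,a'']$ during $[s,s+4n+3]$. The function $t\mapsto t-s-(\pi(t)-a)$ has increments in $\{0,1,2\}$. It is at most $0$ at the start of this interval and at least $2$ at its end. Hence $\pi$ meets both $D_0\cup D_1$ and $D_1\cup D_2$.

On $\mathcal V_n\cap\mathcal V_{n+1}\cap\mathcal R_n$ we can therefore follow the path in $I_n$ until it meets $D_0\cup D_1$, and continue along that diagonal to the site $a'$. From there both $D_1$ and $D_2$ are accessible, and one of them leads to the path in $I_{n+1}$. This switch takes place within $[T_n,T_{n+1}]$, so successive switches occur in the right order. The failure probabilities above are summable. For large $n_0$, an infinite open path thus starts from $I_{n_0}\times\{T_{n_0}\}$ with probability at least $1/2$.

\emph{Step 4. Returns to the root.} With positive probability, the finite set $S_{n_0}\cup\partial S_{n_0}$ is entirely infected at time $3T_{n_0}$. Condition on this, and apply Lemma \ref{lem:comparison} from step $T_{n_0}$ onwards. We find that the event $\mathcal G:=\{\eta_k\ne\emptyset\text{ for all }k\ge T_{n_0}\}$ has positive probability.

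If $T_n\le k<T_{n+1}$ and $\eta_k\ne\emptyset$, then some vertex within distance $n+1$ of $o$ is infected at time $3k$. The infection crosses a given edge in one unit of time with probability at least $\e^{-2}\la/2\ge p$. So it reaches $o$ within $n+1$ time units with conditional probability at least $p^{n+1}$. We make such an attempt at every $(n+1)$-st value of $k$ in $[T_n,2T_n]$. By the Markov property,
\[
\P\big(\mathcal G\cap\{o\notin\xi_t\text{ for all }t\in[3T_n,3T_{n+1}]\}\big)\le(1-p^{n+1})^{T_n/(n+1)}.
\]
This is summable in $n$. By the Borel-Cantelli lemma, almost surely on $\mathcal G$ the root is infected at arbitrarily large times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
If $\kappa>\e^{C_\star}$, Proposition \ref{prop:survival} gives $\la_2\le\e\,\kappa^{-1/C_\star}$; this includes the case $\kappa=\infty$.

For $\la>1$, the process with rates $(\la,\delta)$ is a time change of the process with rates $(1,\delta/\la)$, whose parameter $\kappa$ is at least $\la$. So Proposition \ref{prop:survival} also shows that $\la_2\le\e^{C_\star}$ on every graph. Together the two bounds give $\la_2\le\e^{C_\star+1}\kappa^{-1/C_\star}$ for all values of $\kappa$.
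\end{proof}

\section{Proofs for planar graphs, random environments and critical trees}\label{sec:applications}

By Theorem \ref{thm:main}, it remains in each case to decide whether $\kappa$ is finite.

\subsection{Planar graphs: the mean degree decides}

\begin{proof}[Proof of Corollary \ref{cor:planar}]
We have $|\partial S|\le\sum_{v\in S}d_v$, and the geometric mean of the degrees is at most their arithmetic mean. So $\kappa_n\le a_n$. Conversely, the planar graph induced by $S\cup\partial S$ has at most $3(|S|+|\partial S|)$ edges, so $a_n\le6(1+\kappa_n)$.
\end{proof}

\subsection{Random recovery rates: greedy lattice animals}

\begin{proof}[Proof of Theorem \ref{thm:env}]
Put $W_x:=\log(1/\delta_x)\ge0$ and $M_n:=\max_{S\in\CS_n}W(S)$. The degrees are bounded, so $\kappa<\infty$ if and only if $\liminf_nM_n/n<\infty$.

\emph{Part (b).} For $d=1$ we have $M_n\le\sum_{|x|<n}W_x$, and the law of large numbers applies. For $d\ge2$, Martin \cite{Mar02} proved that $M_n/n$ converges almost surely to a finite constant when the weights are iid, non-negative and satisfy $\int_0^\infty\P(W>u)^{1/d}\,\mathrm du<\infty$.

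\emph{Part (a).} Fix $K\ge1$. Write $x=(i,y)\in\Z\times\Z^{d-1}$, and let $|y|$ be the $\ell^1$-norm. As $r\to\infty$,
\[
\mu_r:=\sum_{|y|\le r}\E\big[W\ind_{\{W\ge K|y|\}}\big]\ \uparrow\ \E\big[W\cdot|\{y:|y|\le W/K\}|\big]=\infty,
\]
since $\E[W^d]=\infty$. Fix $r$ with $\mu_r\in[K,\infty]$, and put
\[
\nu:=1+\sum_{|y|\le r}|y|\,\P(W\ge K|y|).
\]
Then $\nu$ is finite, and $\nu\le1+\mu_r/K\le2\mu_r/K$.

Let $A_m$ consist of the points $(i,y)$ with $0\le i<m$, $|y|\le r$ and $W_{(i,y)}\ge K|y|$, together with a shortest path from each of them to $(i,0)$. This set contains all points $(i,0)$ with $0\le i<m$, so it is connected. By the law of large numbers, almost surely
\[
\limsup_m|A_m|/m\le\nu\qquad\text{and}\qquad\liminf_mW(A_m)/m\ge\mu_r.
\]
For large $n$ and $m=\lfloor n/(2\nu)\rfloor$, the set $A_m$ is therefore contained in a member of $\CS_n$. Hence $\liminf_nM_n/n\ge\mu_r/(2\nu)\ge K/4$. Since $K$ was arbitrary, $\kappa=\infty$ almost surely.
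\end{proof}

\subsection{Kesten's tree: a second moment recursion}

\begin{proof}[Proof of Theorem \ref{thm:kesten}]
We use Corollary \ref{cor:planar}. If $\E[D^\star]=\E[D^2]=\infty$, then the first $n$ spine vertices give $a_n\ge\frac1n\sum_{i<n}D_i^\star\to\infty$ almost surely.

Suppose that $M:=2\E[D^2]<\infty$, and write $c_v$ for the number of children of $v$. In a Galton-Watson tree with offspring distribution $D$, let $Z_h$ be the maximum of $\sum_{v\in S}(c_v-M)$. Here $S$ is either empty, or a connected set that contains the root and lies in generations $0,\dots,h-1$. Then $Z_0=0$, the sequence $(Z_h)$ is non-decreasing, and
\[
Z_{h+1}=(Y-M)^+,\qquad Y:=\sum_{i=1}^D\big(1+Z_h^{(i)}\big),
\]
where the $Z_h^{(i)}$ are copies of $Z_h$, independent of each other and of $D$. Recursions of this form also describe parking on trees \cite{CH22}.

By induction, each $Z_h$ has a finite second moment. Put $m_h:=\E[Z_h]$. We have $Z_{h+1}^2+2MZ_{h+1}\le Y^2$ and $\E[D]=1$, so
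\[
\E[Z_{h+1}^2]+2Mm_{h+1}\le\E[(1+Z_h)^2]+\E[D(D-1)](1+m_h)^2\le\E[Z_h^2]+\E[D^2](1+m_h)^2.
\]
Since $\E[Z_{h+1}^2]\ge\E[Z_h^2]$, it follows that $m_{h+1}\le(1+m_h)^2/4$. Hence $m_h\le1$ for all $h$, and $Z:=\lim_hZ_h$ has mean at most $1$.

In Kesten's tree, let $Q_i$ be $D_i^\star$ plus the sum of the values of $Z$ in the $D_i^\star-1$ trees attached to $v_i$. The $Q_i$ are iid with mean at most $2\E[D^2]$. A set $S\in\CS_n$ contains no spine vertex beyond $v_{n-1}$, so
\[
\sum_{v\in S}d_v\le n+\sum_{v\in S}c_v\le(1+M)n+\sum_{i<n}Q_i.
\]
By the law of large numbers, $(a_n)$ is almost surely bounded.
\end{proof}

\appendix
\section{Proof of the estimates for a single star}

\begin{proof}[Proof of Claim \ref{claim:star}]
We may assume that $\delta\equiv1$. Write $L:=|L_v|$.

\emph{Part (a).} If the center is infected, it stays infected until time $1$ with probability at least $1/\e$. Otherwise some leaf is infected. With probability at least $\e^{-2}\la/2\ge\la/20$, neither this leaf nor the center has a mark in $[0,1]$, and the leaf sends an arrow to the center.

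For $L=0$, parts (b) and (c) are immediate. So let $\la^2L\ge C_0$ with $C_0$ large, and put $\ell:=\lceil\la L/1000\rceil\ge2$. We use Chernoff's bound: a binomial variable with mean $m$ is below $0.6m$ with probability at most $\e^{-m/13}$. Call a leaf \emph{quiet} if it has no mark in $[0,1]$. Except with probability $\e^{-cL}$, at least $L/5$ leaves are quiet.

Suppose that this holds, and that the center is infected on a set of times in $[0,1]$ of measure at least $1/28$, determined without looking at the arrows leaving the center. Each quiet leaf independently receives an arrow at such a time with probability at least $\la/56$. The mean number of these leaves is at least $\la L/280$. Thus, except with conditional probability $\e^{-c\la L}$, at least $\ell$ leaves are infected at time $1$.

\emph{Part (b).} With probability $1/\e$, the center has no mark in $[0,1]$. By the previous paragraph, the cell is infested at time $1$ with probability at least $\e^{-1}(1-2\e^{-c\la L})\ge1/20$.

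\emph{Part (c).} At least $\ell-1\ge\ell/2$ leaves are infected at time $0$. Except with probability $\e^{-c\ell}$, at least $\ell/10$ of them are quiet. Condition on such marks at the leaves, and cut $[0,1]$ into $k:=\lfloor\la\ell/10\rfloor\ge c\la^2L$ equal slots. Call a slot \emph{good} if the center has no mark in it and receives, in its first half, an arrow from an initially infected quiet leaf. The slots are good independently, each with probability at least $\e^{-1}(1-\e^{-1/2})\ge1/7$.

Except with probability $\e^{-ck}$, at least $k/14$ slots are good. The center is then infected on their second halves, which have total length at least $1/28$. Hence the cell is infested at time $1$ with probability at least $1-4\e^{-c\la^2L}$. Repeating this three times gives a failure probability of at most $12\e^{-c\la^2L}$. For large $C_0$ this is at most $\e^{-c\la^2L/2}$.
\end{proof}

\end{document}
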